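\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{In high dimensions ellipsoids need the largest enclosing simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n$ large enough, ellipsoids are the only maximizers of the volume of the smallest enclosing simplex among convex bodies in $\R^n$ of a given volume. If the barycenter of the simplex is prescribed, the bound given by the ball holds up to a factor $1+n^3$. Thus every convex body $K$ lies in a simplex $S$ with the same barycenter such that
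\[
\left(\frac{\vol(S)}{\vol(K)}\right)^{1/n}\le\sqrt{\frac{en}{2\pi}}+o(1),
\]
and this cannot be improved.
\end{abstract}
\maketitle

\section{Introduction}

A classical way to measure how far a convex body is from a simplex is to enclose it in a simplex of least volume. For a convex body $K\subset\R^n$ let
\[
S(K):=\min_{S\supset K}\left(\frac{\vol(S)}{\vol(K)}\right)^{1/n},
\]
where $S$ runs over simplices. Let $S_\circ(K)$ be the same minimum over simplices with the barycenter of $K$.

\begin{problem}
What are the largest values of $S(K)$ and $S_\circ(K)$, and which bodies attain them?
\end{problem}

In the plane $S$ is maximized by parallelograms, as shown by Gross \cite{Gr}. In general, Chakerian \cite{Ch} obtained $S(K)\le n^{1-1/n}$, and the work of Giannopoulos and Hartzoulaki \cite{GH} gives $S(K)\le C\sqrt n\log n$. Galicer, Merzbacher and Pinasco \cite{GMP} proved that $S_\circ(K)\le d\sqrt n$ for an absolute constant $d$. (Their recent bound $C\sqrt{n\log n}$ for arbitrary pairs of bodies \cite{GMP2} does not improve this.) The order $\sqrt n$ is right, since the best simplex for the ball is the regular one and so, as in \cite{GMP},
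\[
S(B_2^n)^n=S_\circ(B_2^n)^n=\beta_n:=\frac{(n+1)^{(n+1)/2}\,n^{n/2}}{n!\,\vol(B_2^n)}.
\]
To our knowledge, neither the asymptotic constant nor the extremal body was known. For symmetric bodies, the route through the Dvoretzky--Rogers parallelepiped \cite{DR,PS} taken in \cite[Section 3]{GMP} misses $\beta_n^{1/n}$ by a factor tending to $2\sqrt e$.

The ball is extremal in two related problems: for inscribed simplices, by Macbeath \cite{Ma}, and for circumscribed simplices with mean width in place of volume, by B\"or\"oczky and Schneider \cite{BS}. For the present problem it is not extremal when $2\le n\le7$, as observed by Hoehner (see \cite[Section 7.2]{GHK}). Our main result is that this failure is confined to low dimensions.

\begin{theorem}\label{main}
There is $n_0$ such that every convex body $K\subset\R^n$, $n\ge n_0$, satisfies
\[
S(K)\le S(B_2^n),
\]
with equality only for ellipsoids. If $K$ is centrally symmetric, the same holds for $S_\circ(K)$.
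\end{theorem}

\begin{theorem}\label{center}
Let $n\ge n_0$ and let $x$ be an interior point of a convex body $K\subset\R^n$. There is a simplex $S\supset K$ with barycenter $x$ and $\vol(S)\le(1+n^3)\beta_n\vol(K)$. In particular,
\[
\sup_K S_\circ(K)=\sqrt{\frac{en}{2\pi}}+O\Big(\frac{\log n}{\sqrt n}\Big).
\]
\end{theorem}

Two points are left open. Our $n_0$ is enormous. We also do not know whether the factor $1+n^3$ can be removed when $x$ is the barycenter of a non-symmetric body.

By duality, we look for large centered simplices inside $K^\circ$. We need some notation. From now on $n$ is large,
\[
R:=n^{10^{-6}},
\]
and $c,C$ are positive absolute constants. We write $(a\otimes b)x=\ip bx a$, $\|\cdot\|_p$ for the Schatten norms and $\|\cdot\|$ for the operator norm. Let $L$ be a convex body with $0$ in its interior and support function $h$. For $u$ uniform on $S^{n-1}$, put
\[
y=\nabla h(u),\quad z=y-u,\quad f=h(u)-1=\ip zu,\quad \Sigma=\E\,z\otimes z,\quad \eta^2=\tr\Sigma .
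\]
We call $L$ \emph{balanced} if
\[
L\subset RB_2^n,\qquad \E y=0,\qquad n\,\E\,y\otimes u=I,\qquad\eta>0,
\]
and $h\nabla h$ is Lipschitz with constant $\max(R^2,R^3\eta^{-2})$. A balanced body is \emph{spread} if some orthogonal projection $\Pi$ satisfies
\begin{equation}\label{spread}
\|n\Pi\Sigma\Pi\|_2^2\le\Gamma n\eta^2,\qquad \E|z-\Pi z|^2\le\Gamma R^{-2}\eta^2,\qquad\eta^2\le\Gamma .
\end{equation}
Here $\Gamma=C_0R$ if $\eta<R^{-20}$ and $\Gamma=C_0\log n$ otherwise, with an absolute constant $C_0$ fixed in Section~\ref{s2}. A matrix is \emph{admissible} if it maps some regular simplex inscribed in $S^{n-1}$ into $L$. Let $\D(L)$ be the maximum of $\log|\det M|$ over admissible $M$.

\begin{theorem}\label{dual}
If $L$ is balanced, then $\D(L)\ge-R^{-4}n\eta^2$. If it is also spread, then $\D(L)\ge R^{-11/4}n\eta^2$.
\end{theorem}

The idea is to apply $\nabla h$ to the vertices of a random regular simplex. For balanced $L$ the resulting determinant is almost that of the identity. We then tilt most of the vertices in response to the others, which produces a strict gain. A small part of this gain pays for centering the simplex.

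Randomly rotated regular simplices appear in Schneider's mean width estimate, see \cite[Section 5]{PP}. Balanced bodies are a regularized form of the minimal mean width position of Giannopoulos and Milman \cite{GM}. The net argument in Lemma~\ref{gain} is that of Milman's proof of Dvoretzky's theorem \cite{MS}. Our use of spherical harmonics to control averages over random subspheres is in the spirit of Klartag and Regev \cite{KR}.

Section~\ref{s2} constructs a balanced body inside the polar of an affine image of $K$. Section~\ref{s3} proves Theorem~\ref{dual} and deduces Theorems~\ref{main} and~\ref{center}. Section~\ref{s4} treats the cube.

\section{A suitable position}\label{s2}

For a unit vector $e$ and a random variable with $|X|\le n$, the tail bound for $\ip ue$ gives
\begin{equation}\label{tail}
\E X\ip ue\le C\sqrt{(\log n)/n}\;\E|X|+n^{-2}.
\end{equation}
Let $L$ be balanced. Then $z$ has no spherical harmonics of degree $0$ or $1$. Since $|z|^2=f^2+|\nabla_Sf|^2$, Poincar\'e's inequality and \eqref{tail} give
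\begin{equation}\label{basic}
\E f=0,\qquad \E f^2\le\frac{\eta^2}n,\qquad h(e)\ge\E\ip ye_+\ge\frac c{\sqrt{n\log n}} .
\end{equation}
In particular $L\supset n^{-1}B_2^n$.

\begin{proposition}\label{position}
Let $(K_p)_{p\in\R^n}$ be a continuous family of convex bodies, all containing one fixed ball and contained in another. There are $p$ and $A\in GL(n)$ such that $K=A^{-1}(K_p-p)$ is either $B_2^n$ or has the following properties. One has $n^{-1}B_2^n\subset K\subset nB_2^n$, and there is a balanced $L\subset K^\circ$ such that
\[
\Delta:=\log\frac{\vol(K)}{\vol(B_2^n)}\ge-CR^{-3}n\eta^2\log n .
\]
Moreover, if $\Delta\le R^{-3}n\eta^2$, then $L$ is spread. If the $K_p$ are all equal and origin-symmetric, one may take $p=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a fixed point.} Let $r$ be the radius of a ball about $0$ containing all $K_p$, and let $\varepsilon$ be very small in terms of $n$ and the family. Consider triples $(p,A,\Sigma')$ with $|p|\le r$, $\varepsilon I\preceq A\preceq\varepsilon^{-1}I$, $\Sigma'\succeq0$ and $\tr\Sigma'\le2R^2$. Put $K=A^{-1}(K_p-p)$ and
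\[
Q=\min(R^{-3}n\Sigma',R^{-1})+R^{-3}(\tr\Sigma')I,
\]
the minimum being taken spectrally. Thus $\|Q\|\le3/R$. Define $L\subset K^\circ\cap RB_2^n$ by
\[
\|x\|_L^2=\max\big(h_K(x)_+^2+\ip{Qx}x,\ R^{-2}|x|^2\big).
\]
The matrix $J=n\E\,y\otimes u$ is positive semidefinite, by Gaussian integration by parts. Send $p$ to the point of $K_p$ nearest to $p-A^{-1}\E y$, send $A$ to the allowed matrix nearest to $A+I-J$, and send $\Sigma'$ to $\Sigma$. This map is continuous, since gradients of convergent convex functions converge almost everywhere. By Brouwer's theorem it has a fixed point. (In the symmetric case keep $p=0$; then $\E y=0$ automatically.) At the fixed point,
\[
\Sigma'=\Sigma,\qquad 0\in K,\qquad \ip{\E y}x\ge0\ \ (x\in K),\qquad I-J=J_+-J_-,
\]
where $J_\pm\succeq0$ are supported on the eigenspaces $E_\pm$ of $A$ for $\varepsilon^{\mp1}$.

If $\eta=0$, then $L=B_2^n$ and $Q=0$, so $K=B_2^n$. Assume $\eta>0$. The function $\frac12\|\cdot\|_L^2$ is strongly convex with modulus $\min(R^{-2},R^{-3}\eta^2)$. Its conjugate is $\frac12h^2$, so $w:=h\nabla h$ has the required Lipschitz constant. On the open set $\Omega=\{|y|<R\}$, the relation $u\in\partial(\frac12\|\cdot\|_L^2)(w)$ yields
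\begin{equation}\label{normal}
u-hQy\in h\sqrt{1-\ip{Qy}y}\;K .
\end{equation}

\emph{Step 2: $L$ is balanced.} If $e\in E_-$ is a unit vector, then $K$ contains a segment $x_0+[-1,1]\,r_0\varepsilon^{-1}e$, with $r_0$ the radius of the inner ball. As $y\in K^\circ$ and $\ip{\E y}{x_0}\ge0$, we get $\E|\ip ye|\le\varepsilon/r_0$. This contradicts $\ip{Je}e\ge1$. So $E_-=\{0\}$, $J\preceq I$ and $\E h=\tr J/n\le1$. On $E_+$ we have $\|x\|_L\le2|x|/\sqrt R$, so $h(u)\ge\frac12\sqrt R\,|P_{E_+}u|$. Hence $\dim E_+\le Cn/R$ and $\E h\ge1-C/R$. Since $h$ is $R$-Lipschitz, $\Pro(h<1/2)\le e^{-\sqrt n}$.

Let $q=\Pro(\Omega^c)\le2\eta^2/R^2$. If $\eta^2>R$, then $q=0$, because $\ip{Qy}y\le1$. If $\eta^2\le R$, the median of $|w|$ is at most $C\sqrt R$, while $|w|\ge R/2$ on $\Omega^c\cap\{h\ge1/2\}$. Concentration then gives $q\le Ce^{-c\log^2n}$ as soon as $\eta^2\ge R^2n^{-1/2}\log n$. Altogether,
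\begin{equation}\label{q}
q\le\min\big(2\eta^2R^{-2},\,2n^{-1/2}\log n\big),\qquad q\le n^{-1}\ \text{ if }\eta\ge R^{-20}.
\end{equation}

Let $e$ be a unit vector with $\ip{\E y}{Qe}\le0$, and put $X=\ip{u-Qy}e$. Then $\E X\ge0$ and $\E X\ip ue\ge1/(2n)$, so $\E X_+\ge c/\sqrt{n\log n}$ by \eqref{tail}. On $\Omega\cap\{h\ge1/2\}$, \eqref{normal} gives $X\le h_K(e)+2|h-1||\ip ue|$. Elsewhere $X\le|\ip ue|+2/\sqrt R$, as $|Qy|^2\le\|Q\|$. By \eqref{q} and $\E(h-1)^2\le CR^{-2}$, we get
\[
\E X_+\le h_K(e)+o\big((n\log n)^{-1/2}\big).
\]
Hence $h_K(e)\ge1/n$. If $\E y\ne0$, the choice $e=-\E y/|\E y|$ contradicts $h_K(e)\le0$. So $\E y=0$, every $e$ is allowed, and $K\supset n^{-1}B_2^n$. This excludes $E_+\neq\{0\}$, so $J=I$. Finally $K\subset L^\circ\subset nB_2^n$ by \eqref{basic}.

\emph{Step 3: the volume.} Let $w_Q$ be the gradient of the conjugate of $\frac12(h_K(x)^2+\ip{Qx}x)$. Then $0\preceq\nabla w_Q\preceq Q^{-1}$, and $w_Q=w$ on the cone over $\Omega$. With $t=n^{-3}$, the map $F(x)=x-(1-t)Qw_Q(x)$ is homogeneous and Lipschitz. It is injective, since $Q^{-1}F$ is the gradient of a strictly convex function. The area formula gives
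\[
e^\Delta\ge\E\,1_\Omega\,\|F(u)\|_K^{-n}\det\nabla F(u).
\]
On $\Omega$, \eqref{normal} gives $\|F(u)\|_K\le h\,(\sqrt{1-\ip{Qy}y}+tnR\|Q\|)$. Also $\log(1-(1-t)\lambda)\ge\lambda\log t$ for $\lambda\in[0,1]$. So the logarithm of the integrand is at least
\[
-nf+\tfrac n2\ip{Qy}y-\|Q\|-3\log n\,\tr(Q\nabla w).
\]
We have $\tr Q\le2R^{-3}n\eta^2$ and $n|\E1_\Omega f|=n|\E1_{\Omega^c}f|\le\sqrt n\,\eta^2$. By the divergence theorem and \eqref{basic},
\[
\E\tr(Q\nabla w)=\tr Q+n\E f\ip y{Qu}\le\tr Q+R\eta\|Q\|_2\le2\tr Q+R\eta^2 .
\]
Jensen's inequality on $\Omega$ now yields
\[
\Delta\ge\tfrac n2\E1_\Omega\ip{Qy}y-CR^{-3}n\eta^2\log n,
\]
which proves the lower bound. If $\Delta\le R^{-3}n\eta^2$, it also shows that
\[
\tr(Qn\Sigma)\le n\E\ip{Qy}y\le CR^{-3}n\eta^2\log n+nq .
\]
Let $\Pi$ be the spectral projection of $n\Sigma$ for $[0,R^2]$. The left side equals
\[
R^{-3}\|n\Pi\Sigma\Pi\|_2^2+R^{-1}n\E|z-\Pi z|^2+R^{-3}n\eta^4,
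\]
so \eqref{spread} follows from \eqref{q}.
\end{proof}

\section{A probabilistic approach}\label{s3}

In this section $L$ is balanced. We prove Theorem~\ref{dual} in two propositions, according to the size of $\eta$. All random choices below can be made measurably.

Let $u_1,\dots,u_{n+1}$ be the vertices of an inscribed regular simplex, rotated by a uniform element of $SO(n)$. Write $y_i=y(u_i)$ and $z_i=z(u_i)$, and let $\E_k$ denote expectation given $u_1,\dots,u_k$. With $c_n=n/(n+1)$, put
\[
[a]=c_n\sum_ia_i\otimes u_i,\qquad N_k=c_n\sum_{i\le k}z_i\otimes u_i,\qquad N=N_{n+1}.
\]
Then $[u]=I$ and $\|[a]\|_2^2\le\sum|a_i|^2$. If $\sum a_i=0$, then $[a]u_i=a_i$; so $[a]$ is admissible if also all $a_i\in L$. Given $u_1,\dots,u_k$, the other vertices form a random regular simplex on a sphere in $b+\{u_1,\dots,u_k\}^\perp$. Its center is $b=-\frac1{n+1-k}\sum_{i\le k}u_i$, and $|b|^2=\frac k{n(n+1-k)}$.

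We use three known facts, with the Hilbert--Schmidt distance on $SO(d)$.
\begin{itemize}
\item A $1$-Lipschitz function on $SO(d)$, or on a product of spheres $S^{d-1}$, deviates from its mean by more than $s$ with probability at most $Ce^{-cds^2}$ \cite{MS}.
\item If $\mathcal B\subset SO(d)$ has measure $\beta\le1/2$, the points at distance more than $s$ from $\mathcal B^c$ have measure at most $\beta e^{-cds^2}$. This follows from Gaussian isoperimetry under $\mathrm{Ric}\ge cd$ \cite{BL}.
\item For $\phi_i\ge0$ one has $\E\prod\phi_i(u_i)^{c_n/2}\le\prod(\E\phi_i(u))^{c_n/2}$ \cite[Section 3.2.1]{BCLM}.
\end{itemize}
We also use spherical harmonics \cite{Gro}. Let $(u,u')$ be a rotation invariant pair in $S^{d-1}$, $d\ge5$, and $\tau=\ip u{u'}$. For a Hilbert space valued $F$ with harmonic components $F_l$,
\begin{equation}\label{FH}
\E\big[\ip{F(u)}{F(u')}\,\big|\,\tau\big]=\sum_lP_l(\tau)\,\E|F_l|^2,\qquad P_l(\tau)=\E\big(\tau+i\sqrt{1-\tau^2}\,s\big)^l,
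\end{equation}
where $s$ is a coordinate of a uniform point of $S^{d-2}$. The modulus $\varrho$ of the last bracket satisfies $\varrho^2\le\tau^2+s^2$ and $1-\varrho^2=(1-\tau^2)(1-s^2)$. Since $l\varrho^{l-1}\le2\varrho/(1-\varrho)$ for $l\ge2$, we obtain
\begin{equation}\label{P}
|P_l(\tau)|\le\tau^2+\frac1{d-1},\qquad |P_l'(\tau)|\le C\,\frac{|\tau|+d^{-1/2}}{(1-\tau^2)^{3/2}}\qquad(l\ge2).
\end{equation}
Likewise $|P_l(-1/d)|\le Cd^{-3/2}$ for $l\ge3$.

If $\eta\ge R^{-20}$, put $\hat y=hy/\max(h,1/2)$. This is an $L$-valued, $R^{45}$-Lipschitz map that equals $y$ outside a set of measure $e^{-\sqrt n}$.

\begin{lemma}\label{frames}
Let $H_k=\E_k\,z_{k+1}\otimes u_{k+1}$.
\begin{enumerate}
\item[(a)] $\E|\sum_{i\le k}(F(u_i)-\E F)|^2\le3k\,\E|F|^2$ for every Hilbert space valued $F$.
\item[(b)] $\E\|H_k\|_2^2\le C\eta^2(n-k)^{-3/2}$ for $k\le n-2$.
\item[(c)] If $\delta$ depends on at most $n/2$ vertices, including $u_j$ but not $u_i$, then $|\E\ip{z_i}{u_j}\ip{u_i}\delta|\le Cn^{-5/4}\eta(\E|\delta|^2)^{1/2}$. Hence $|\E\tr N_k^2|\le Cn^{3/4}\eta^2$.
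\item[(d)] $\E\|N^2\|_2^2\le C(n\eta^4+R^2\eta^2)\log n$.
\item[(e)] If $L$ is spread, then $\E\|N_k-\Pi N_k\|_2^2\le Ck\eta^2/R$ and $\E\|\Pi N_k\|_4^4\le Ck\eta^2R^2$. If $\eta\ge R^{-20}$, the last $R^2$ can be replaced by $\log n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{FH}, since $|P_l(-1/n)|\le2/n$ for $l\ge1$.

For (b), take two conditionally independent copies of $u_{k+1}$, with scalar product $\tau$. Then $\E\|H_k\|_2^2=\sum_{l\ge2}\E\tau P_l(\tau)\,\E|z^{(l)}|^2$, where $z^{(l)}$ are the harmonics of $z$. Now use \eqref{P}.

For (c), condition on $k=\lfloor n/2\rfloor$ vertices. The expectation becomes $\E\ip{H_k^Tu_j}\delta$. By symmetry in these vertices, $\E|H_k^Tu_j|^2\le2\E\|H_k\|_2^2/k$. The diagonal terms of $\tr N_k^2$ are bounded by \eqref{basic}.

For (d), we first improve (b) for $k=1$. In this case $\E P_l(\tau)=P_l(-1/n)^2$. Also $\tau P_l=(1-\alpha_l)P_{l+1}+\alpha_lP_{l-1}$ with $\alpha_l=l/(2l+n-2)$. Hence $\E\|H_1\|_2^2\le C\eta^2n^{-3}$. Now $\|N^2\|_2^2\le\sum|Nz_i|^2$, and (a), applied in $u_1^\perp$, gives
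\[
\E|Nz_1|^2\le C\big(\E f^2|z|^2+n^2\E|H_1z_1|^2+n\E\ip{u_2}{z_1}^2|z_2|^2\big).
\]
The first two terms are at most $CR^2\eta^2/n$. Given $u_1$, we have $n\ip{u_2}{z_1}^2\le C|z_1|^2\log n$ except with probability $n^{-10}$. Finally, $\E|z_1|^2|z_2|^2\le\eta^4+CR^2\eta^2/n$ by \eqref{FH}.

In (e) the first bound is immediate. By (a) and \eqref{spread},
\[
\E\|\Pi N_k\|_4^4\le\E\Big\|\sum_{i\le k}\Pi z_i\otimes\Pi z_i\Big\|_2^2\le Ck(\Gamma\eta^2+\E|z|^4).
\]
Always $\E|z|^4\le CR^2\eta^2$. If $\eta\ge R^{-20}$, concentration of $|\hat y-u|$ gives $\E|z|^4\le C\eta^4\le C\eta^2\log n$.
\end{proof}

\begin{lemma}\label{det}
Let $A$ be a real $n\times n$ matrix with $A^2=X+X'$. There is $\tau\ge0$ such that
\[
\log|\det(I+A+\tau I)|-n^2\tau\ge\tr A-\tfrac12\tr A^2-C\log n\,\big(\|X\|_{4/3}^{4/3}+\|X'\|_1\big).
\]
If $I+A$ is admissible, the left side is at most $\D(L)$.
\end{lemma}

\begin{proof}
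If an eigenvalue satisfies $|\lambda|\le1/2$, then $\log|1+\lambda+\tau|\ge\operatorname{Re}(\lambda-\lambda^2/2)-|\lambda|^3$ for all $\tau\ge0$. If all eigenvalues are of this kind, take $\tau=0$. Otherwise average over $\tau\in[0,n^{-2}]$; for every $\lambda$, the mean of $\log|1+\lambda+\tau|$ is at least $-C\log n$. In both cases the error is at most $C\log n\sum\psi(|\lambda|^2)$, where $\psi(s)=\int_0^s\min(1,\sqrt x)\,dx$.

The function $\psi$ is convex, increasing, $1$-Lipschitz and at most $s^{4/3}$. The majorization inequalities of Weyl and Ky Fan \cite{Bh} therefore bound the sum by $\|X\|_{4/3}^{4/3}+\|X'\|_1$. Finally, $(I+A+\tau I)/(1+n\tau)$ is admissible, since $L\supset n^{-1}B_2^n$.
\end{proof}

\begin{lemma}\label{centering}
Let $n/2\le d\le n$ and $1\le k\le n$. Let $\nu$ be a probability measure on $S^{d-1}$ with $\int x\otimes x\,d\nu\preceq\frac2kI$. Let $\phi:S^{d-1}\to L$ be $\lambda$-Lipschitz, with $\lambda\ge1$ and $|\E\phi|\le n^{-4}$. With probability at least $1-e^{-n}$ over $U\in SO(d)$, there is an $L$-valued $\psi$ with
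\[
\int\psi\,d\nu=0,\qquad\int|\psi(x)-\phi(Ux)|^2d\nu\le CR\lambda\sqrt{(\log n)/k}.
\]
\end{lemma}

\begin{proof}
Let $W(x,a)=\max_{v\in L}(\ip va-|v-\phi(x)|^2)$. By the minimax theorem, the least value of the second integral is $-\min_a\int W(Ux,a)\,d\nu$. Only $|a|\le4nR^2$ matters, since $W\ge|a|/n-4R^2$. For such $a$, the mean of $\int W(Ux,a)\,d\nu$ is at least $\ip{\E\phi}a\ge-1/n$. This integral is $CR\lambda k^{-1/2}$-Lipschitz in $U$ and $R$-Lipschitz in $a$. Apply concentration to the $e^{Cn\log n}$ points of a $1/n$-net.
\end{proof}

\subsection{Tilting the vertices}
The next lemma is the source of the strict gain. Put $\theta=R^{-1/20}$ and $m=\lfloor\theta n\rfloor$.

\begin{lemma}\label{gain}
Let $L$ be spread and write $u=u_{m+1}$. There is $\delta=\delta(u_1,\dots,u_m;u)$ with $y(u)+\delta\in L$ and the following properties.
\begin{enumerate}
\item[(a)] $\E\ip\delta{u-N_m^Tu}\ge c\theta\eta^2$ and $\E|\delta|^2\le C\eta^2$.
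\item[(b)] $\E|\E_m\delta|^2\le CR^5\eta^2/n$ and $\E\|\E_m\,\delta\otimes u\|_2^2\le C\theta\eta^2/n$.
\item[(c)] If $\eta\ge R^{-20}$ and $t\in[0,1]$, there is $y^*=y^*(u_1,\dots,u_m;u)\in L$ with $\E_my^*=0$ and $\E|y^*-y(u)-t\delta|^2\le n^{-1/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G=\operatorname{span}(u_1,\dots,u_m)$, $b=P_Gu$, $G_0=G\cap b^\perp$ and $T=-N_m^T$. Note that $|b|^2\le1/n$. Put
\[
k=\max(10,\lceil n\eta^2R^{-3}\rceil)<m .
\]
We generate $u=b+v$ by choosing a uniform $k$-dimensional subspace $F\subset G^\perp$, and then $v$ uniformly on the sphere of radius $r=\sqrt{1-|b|^2}$ in $F$. Let $\E_v$ denote the average over $v$. Given $(b,F)$, the space $G_0$ is a uniform $(m-1)$-dimensional subspace of $W=(F+\R b)^\perp$. Put
\[
T_F=P_{G_0}TP_F,\qquad\xi=\|T_F\|_1/k,\qquad\Xi=\|TP_F\|_2/\sqrt k\ge\xi .
\]

\emph{Step 1: the size of $\xi$.} Since $\|T\|_2^2\le\sum_{i\le m}|z_i|^2$, Lemma~\ref{frames}(a) gives
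\begin{equation}\label{Xi}
\E\Xi^2\le C\theta\eta^2,\qquad\E\Xi^4\le Cn^{-2}\E\|T\|_2^4\le C\theta\eta^2(\theta\eta^2+R^2/n).
\end{equation}
We claim that $\E\xi^2\ge c\theta\eta^2$. We have $\|TP_{G^\perp}\|_2^2\ge\frac14\sum_{i\le m}|P_{G^\perp}z_i|^2$, and $\E|P_{G^\perp}z_i|^2\ge\eta^2/2$ by \eqref{basic}. The component of $T$ along $b$ has squared norm at most $|\sum_{i\le m}z_i|^2/m$, whose mean is at most $3\eta^2$. Hence $\E\|T_F\|_2^2\ge ck\theta\eta^2$. This proves the claim if $k=10$.

Otherwise $10<k\le2n\eta^2R^{-3}$. Put $T'=P_{G_0}T\Pi P_F$. Averaging over $F$ and using Lemma~\ref{frames}(e), we get $\E\|T_F-T'\|_2^2\le Ck\theta\eta^2/R$ and
\[
\E\|T'\|_4^4\le C\Big(\frac{k^2}{n^2}\E\|\Pi N_m\|_4^4+\frac k{n^2}\E\|T\|_2^4\Big)\le Ck\theta^2\eta^4 .
\]
H\"older's inequality $\E\|T'\|_2^2\le(\E\|T'\|_1)^{2/3}(\E\|T'\|_4^4)^{1/3}$ gives $\E\|T'\|_1\ge ck\sqrt\theta\,\eta$. As $\|T_F-T'\|_1\le\sqrt k\,\|T_F-T'\|_2$, the claim follows.

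\emph{Step 2: good tilts.} Fix a small constant $\varepsilon$ and a large constant $C_1$. Put $\xi_0^2=\min(\varepsilon^2,R^4k/n)$. For dyadic $\rho\le\xi_0/4$ and a linear isometry $V:F\to W$, let
\[
u_V=b+\sqrt{1-\rho^2}\,v+\rho Vv,\qquad\zeta=z(u_V)-z(u).
\]
Call $V$ \emph{good} if
\begin{equation}\label{good}
\|\E_v\,\zeta\otimes v\|_2\le\frac{\varepsilon\rho}{\sqrt k},\qquad|\E_v\zeta|^2\le\frac{R^5\rho^2}n,\qquad\E_v|z(u_V)|^2\le\frac{C_1\rho^2}\theta .
\end{equation}
When $\eta\ge R^{-20}$, we also require an $L$-valued $\psi_V(v)$ with $\E_v\psi_V=0$ and $\E_v|\psi_V-y(u_V)|^2\le n^{-0.4}$. Goodness depends only on $(b,F,V,\rho)$.

Let $\beta_\rho$ be the probability that a uniform $V$ is not good. If $v,\tilde v$ are independent copies and $s=\ip v{\tilde v}$, then \eqref{FH} gives
\[
\E\big[\ip{\zeta(v)}{\zeta(\tilde v)}\,\big|\,s\big]=2\sum_{l\ge2}\Big(P_l(|b|^2+s)-P_l\big(|b|^2+\sqrt{1-\rho^2}\,s\big)\Big)\E|z^{(l)}|^2 .
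\]
By \eqref{P}, this is at most $C\eta^2\rho^2|s|(|s|+n^{-1/2})(r^2-|s|)^{-3/2}$ in absolute value. As $k\ge10$, it follows that
\[
\E|\E_v\zeta|^2\le C\eta^2\rho^2k^{-1},\qquad\E\|\E_v\,\zeta\otimes v\|_2^2\le C\eta^2\rho^2k^{-3/2}.
\]
The variable $Y=\E_v|z(u_V)|^2$ has mean $\eta^2$, and its law does not depend on $\rho$. So $\sum_\rho\rho^2\,\Pro(\theta Y>C_1\rho^2)\le2\theta\eta^2/C_1$. When $\eta\ge R^{-20}$ we have $k\ge nR^{-43}$, and Lemma~\ref{centering} for $\hat y$ provides $\psi_V$ with probability at least $1-1/n$. By Markov's inequality,
\begin{equation}\label{sum}
\sum_\rho\rho^2\beta_\rho\le C\eta^2\xi_0^2\Big(\frac1{\varepsilon^2\sqrt k}+\frac n{kR^5}\Big)+\Big(\frac2{C_1}+o(1)\Big)\theta\eta^2\le\frac3{C_1}\theta\eta^2 .
\end{equation}

Say that $\rho$ \emph{succeeds} if every isometry $V_0:F\to G_0$ satisfies $\|V-V_0\|_2\le\varepsilon\sqrt k$ for some good $V$. Fix $(b,F)$, and suppose the bad isometries have measure $\beta\le1/2$. Write $G_0$ as a random rotation of a fixed subspace of $W$. The isometries into this subspace have an $\varepsilon/2$-net, in operator norm, of size at most $(5/\varepsilon)^{km}$. After the rotation, each of its elements is farther than $\varepsilon\sqrt k/2$ from the good set with probability at most $\beta e^{-c\varepsilon^2nk}$. Since $m=o(n)$, the scale $\rho$ fails with conditional probability at most $\beta$. Allowing also for $\beta>1/2$, we get $\Pro(\rho\text{ fails})\le2\beta_\rho$.

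\emph{Step 3: the choice of $\delta$.} If $0<\xi\le\xi_0$, take the dyadic $\rho\in(\xi/8,\xi/4]$. Take an isometry $V_0:F\to G_0$ with $\tr(V_0^TT_F)=k\xi$. If $\rho$ succeeds, choose a good $V$ with $\|V-V_0\|_2\le\varepsilon\sqrt k$ and put $\delta'=y(u_V)-y(u)$. In all other cases put $\delta'=0$ and $\rho=0$. These choices do not depend on $v$. Let $\delta$ be the expectation of $\delta'$ given $u_1,\dots,u_{m+1}$.

Suppose that $\rho>0$. Write $u_V-u=\Lambda v$ with $\Lambda$ linear, so that $\delta'=\Lambda v+\zeta$. By \eqref{good},
\begin{equation}\label{lin}
\E_v\delta'=\E_v\zeta,\qquad\Big\|\E_v\,\delta'\otimes v-\frac\rho kV_0\Big\|_2\le\frac{3\varepsilon\rho}{\sqrt k}.
\end{equation}
As $y(u_V)$ maximizes $\ip\cdot{u_V}$ on $L$, we have $\ip{\delta'}u\ge-\ip{\delta'}{\Lambda v}$. Therefore
\[
\E_v\ip{\delta'}{u+Tu}\ge\rho\xi-3\varepsilon\rho\,\Xi-2\rho^2-|\E_v\zeta||Tb|\ge\frac{\xi^2}{16}-\varepsilon\Xi^2-\frac{R^{5/2}}n\,\Xi\,\|T\|_2 .
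\]
The last term has mean $o(\theta\eta^2)$. By \eqref{Xi} and $\eta^2\le C\log n$, so does $\xi^21_{\xi>\xi_0}\le\Xi^4/\xi_0^2$. By \eqref{sum}, the failing scales contribute at most $C\theta\eta^2/C_1$ to $\E\xi^2$. Step 1 now gives the first part of (a), for suitable $\varepsilon$ and $C_1$. The second part of (a) and the first part of (b) follow from \eqref{good}, \eqref{lin} and $\E\rho^2\le C\theta\eta^2$.

For any matrix $B$ determined by $u_1,\dots,u_m$, \eqref{lin} gives
\[
\E_m\ip{\delta'}{Bv}\le\E_m\,2\rho\,\|BP_F\|_2/\sqrt k\le C(\E_m\rho^2)^{1/2}\|B\|_2/\sqrt n .
\]
This bounds $\E_m\,\delta\otimes v$ as required in (b), and the term $\E_m\delta\otimes b$ is smaller.

For (c), Lemma~\ref{centering} also gives a centered approximation $\psi$ of $y(b+v)$; put $\psi=0$ on the exceptional event. Take $(1-t)\psi+t\psi_V$ if $\rho>0$, and $\psi$ otherwise. Let $y^*$ be the expectation of this given $u_1,\dots,u_{m+1}$.
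\end{proof}

\subsection{Small deviations}
For $y_1',\dots,y_{n+1}'\in L$ define the nonnegative convex cost
\[
\mathcal K(y')=\sum_i\big(|y_i'-u_i|^2+\ip{y_i-y_i'}{u_i}\big).
\]

\begin{lemma}\label{corrector}
Let $\eta<R^{-20}$, and let $s$ be a random vector with $\E|s|^2\le R^6n\eta^2$. There is an event $\mathcal G$ with $\Pro(\mathcal G^c)\le R^{30}\eta^2$ on which there exist $y_i'\in L$ with $\sum y_i'=-R^{10}s$, and $\E1_{\mathcal G}\mathcal K(y')\le R^3n\eta^2$.
\end{lemma}

\begin{proof}
Put $s_0=\sum y_i$, so that $\E|s_0|^2\le Cn\eta^2$. For unit vectors $u_i'$ we have $\ip{y_i-y(u_i')}{u_i}\le\ip{y_i-y(u_i')}{u_i-u_i'}$. So the points $y_i'=y_i+\lambda_i(y(u_i')-y_i)$, with $\lambda_i\in[0,1]$, satisfy
\begin{equation}\label{cost}
\mathcal K(y')\le C\sum\big(|z_i|^2+|u_i-u_i'|^2+\lambda_i|z(u_i')|^2\big).
\end{equation}
The sums $\sum y_i'$ of the configurations whose cost is below a given level form a convex set. We bound its support function from below.

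\emph{Case $n\eta^2\ge R^{-2}$.} By \eqref{basic}, $\E\ip ye_+\ge8\alpha$ for all unit $e$, where $\alpha=c/\sqrt{n\log n}$. Hence $\ip ye\ge2\alpha(1+|z|^2/\eta^2)$ on a set of measure at least $4\alpha/R$. Splitting this set dyadically according to $1+|z|^2/\eta^2$, we find $\lambda\in(0,1]$ and a closed set $\mathcal A_e$ of measure at least $n^{-2}$ on which
\[
\lambda\ip ye\ge\alpha,\qquad\lambda|z|^2\le\eta^2.
\]
By concentration on the sphere and on $SO(n)$, with probability at least $1-e^{-n}$ we have $\sum\operatorname{dist}(u_i,\mathcal A_e)^2\le C\log n$ for all $e$ in an $n^{-2}$-net. Take $u_i'\in\mathcal A_e$ nearest to $u_i$, and $\lambda_i=\lambda$. Then $\ip{\sum y_i'}e\ge n\alpha-|s_0|$. So every vector of norm at most $n\alpha-|s_0|-1$ is a sum of cost at most $C(\sum|z_i|^2+n\eta^2+\log n)$. Chebyshev's inequality finishes this case.

\emph{Case $n\eta^2<R^{-2}$.} For dyadic $\rho\le n^{-1/2}$ and a unit vector $e$, let $u_i'=(u_i+\rho e)/|u_i+\rho e|$. The density of $u_i'$ is at most $2e^{n\rho|\ip\cdot e|}$, which is bounded in $L^2$. So the event $\max(|z_i|,|z(u_i')|)>\rho/20$ has probability at most $C\eta/\rho$. Put $\lambda_i=0$ on this event and $\lambda_i=1$ otherwise. By the inequality from \cite{BCLM}, at least half of the $\lambda_i$ equal $1$, except with probability $(C\eta/\rho)^{n/6}$. When this happens,
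\[
\Big\langle\sum y_i'-s_0,e\Big\rangle\ge n\rho/3,\qquad\Big|\sum y_i'-s_0\Big|\le2n\rho,
\]
because $\ip{u_i'-u_i}e=\rho(1-\ip{u_i}e^2)+O(\rho^2)$. Let $e$ run over a $\frac1{12}$-net. Except with probability $(C_2\eta/\rho)^{n/6}$, the sums of cost at most $C(\sum|z_i|^2+n\rho^2)$ then cover $s_0+\frac{n\rho}6B_2^n$.

Use the least dyadic $\rho\le n^{-1/2}$ for which this covering holds and
\[
\rho\ge\max\big(2C_2\eta,\ 6(R^{10}|s|+|s_0|)/n\big).
\]
Let $\mathcal G$ be the event that such a $\rho$ exists. Summing the failure probabilities over the scales gives $\E1_{\mathcal G}\rho^2\le C\eta^2$. Looking at the largest scale gives $\Pro(\mathcal G^c)\le CR^{26}\eta^2+(C\sqrt n\,\eta)^{n/6}\le R^{30}\eta^2$.
\end{proof}

\begin{proposition}\label{small}
Theorem~\ref{dual} holds if $\eta<R^{-20}$.
\end{proposition}

\begin{proof}
If $L$ is spread, let $t=R^{-5/2}$, $\delta_j=\delta(u_1,\dots,u_m;u_j)$ for $j>m$, and $\delta_j=0$ for $j\le m$. Otherwise let $t=0$ and all $\delta_j=0$; the terms containing $t$ below are then absent. Put $\tilde y_i=y_i+t\delta_i\in L$, $D=[\delta]$ and $s=\sum\tilde y_i$. Lemma~\ref{gain}(b) and Lemma~\ref{frames}(a), applied also in $\{u_1,\dots,u_m\}^\perp$, give $\E|s|^2\le CR^5n\eta^2$.

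Take $y'$ and $\mathcal G$ from Lemma~\ref{corrector}, and let $\sigma=1/(1+R^{10})$. On $\mathcal G$ the points $(1-\sigma)\tilde y_i+\sigma y_i'$ lie in $L$ and sum to zero. Hence $I+A$ is admissible, where
\[
A=N+tD+\sigma D',\qquad D'=[y'-\tilde y].
\]
We apply Lemma~\ref{det} with $X=N^2+t(\Pi ND+D\Pi N)$ and integrate over $\mathcal G$.

Since $\ip{\delta_i}{u_i}\le0$, we have $\tr D'\ge-\mathcal K(y')$. Also $\E1_{\mathcal G}\|D'\|_2^2\le CR^3n\eta^2$. So all terms involving $\sigma$ contribute at most $R^{-6}n\eta^2$ to the loss. By Lemma~\ref{frames}(c), Lemma~\ref{gain}(a) and \eqref{basic},
\[
\E\tr N=0,\qquad|\E\tr N^2|\le Cn^{3/4}\eta^2,\qquad t\,\E(\tr D-\tr ND)\ge ct\theta n\eta^2 .
\]
Restricting these expectations to $\mathcal G$ costs at most $CR^{-5}n\eta^2$. Indeed, $\tr D\le0$ and $\E\|D\|_2^2\le Cn\eta^2$, while Lemma~\ref{frames}(a) and the Cauchy--Schwarz inequality give
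\[
\E1_{\mathcal G^c}|\tr N|\le CR^{15}\eta^2,\qquad\E1_{\mathcal G^c}\|N\|_2^2\le CR^{-10}n\eta^2 .
\]
Finally, by H\"older's inequality and Lemma~\ref{frames}(d),(e),
\begin{align*}
\E\|N^2\|_{4/3}^{4/3}&\le(\E\|N\|_2^2)^{2/3}(\E\|N^2\|_2^2)^{1/3}\le R^{-13}n\eta^2,\\
\E(\|\Pi N\|_4\|D\|_2)^{4/3}&\le CR^{2/3}n\eta^2,\\
\E\|N-\Pi N\|_2\|D\|_2&\le CR^{-1/2}n\eta^2 .
\end{align*}
Therefore
\[
\Pro(\mathcal G)\,\D(L)\ge n\eta^2\Big(ct\theta-C\log n\,\big(t^{4/3}R^{2/3}+tR^{-1/2}+t^2\big)-CR^{-5}\Big).
\]
The two values of $t$ give the two assertions.
\end{proof}

\subsection{Large deviations}
Now $\eta\ge R^{-20}$, and we can afford errors of size $n^{0.998}$. Put $\varepsilon=n^{-1/100}$ and $\Phi(M)=\frac12\log\det(M^TM+\varepsilon^2I)$. The matrix $\Theta=(M^TM+\varepsilon^2I)^{-1}M^T$ has norm at most $1/\varepsilon$, and
\begin{equation}\label{Phi}
|\Phi(M+Y)-\Phi(M)|\le\|Y\|_1/\varepsilon,\qquad\Phi(M+Y)\ge\Phi(M)+\log|\det(I+\Theta Y)| .
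\end{equation}
The first inequality holds because $\Theta^T$ is the gradient of $\Phi$. The second is the Cauchy--Schwarz inequality for the maximal minors of $\binom M{\varepsilon I}$ and $\binom{M+Y}{\varepsilon I}$.

\begin{lemma}\label{rounding}
Let $\eta\ge R^{-20}$ and $0\le k\le n/2$. Fix $u_1,\dots,u_k$ and write $u=u_{k+1}$. Let $y_1^*,\dots,y_k^*\in L$ have sum zero, and let $y^*(u)\in L$ satisfy $\E_ky^*=0$. Then $\D(L)\ge\Phi(M^*)-n^{0.998}$, where
\[
M^*=c_n\sum_{i\le k}y_i^*\otimes u_i+c_n(n+1-k)\,\E_k\,y^*\otimes u .
\]
\end{lemma}

\begin{proof}
All expectations are conditional on $u_1,\dots,u_k$. Put $\mu=n^{-1/50}$ and consider the saddle point problem
\[
\min_{\|B\|\le1,\ a\in\R^n}\ \max_{\phi(u)\in L}\ \E\Big(\ip{\phi-y^*}{Bu+a}-\frac\mu2|\phi|^2\Big).
\]
The minimum is attained, as $0$ is interior to $L$. The optimal $\phi(u)$ is the point of $L$ nearest to $(Bu+a)/\mu$, so $\phi$ is $1/\mu$-Lipschitz. Optimality in $a$ gives $\E\phi=0$. Optimality in $B$ and comparison with $\phi=y^*$ give $\|\E(\phi-y^*)\otimes u\|_1\le\mu R^2/2$. Thus replacing $y^*$ by $\phi$ changes $\Phi(M^*)$ by at most $n^{0.99}R^2$.

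Let $\ell$ be the degree one component of $\phi$ on the sphere where $u$ lies, and put $g=\phi-\ell$. By Poincar\'e's inequality, $g$ is $C/\mu$-Lipschitz. Also $|g|\le C/\mu$ and $\E|g|^2\le R^2$. We have the exact identity
\[
\sum_{j>k}\ell(u_j)\otimes u_j=(n+1-k)\,\E\,\phi\otimes u .
\]
Now add the matrices $c_ng(u_j)\otimes u_j$, $j>k$, one at a time. By \eqref{Phi}, the $j$th addition lowers $\Phi$ by at most
\[
\frac C{\mu\varepsilon}\min\big(1,|\ip{\Theta g(u_j)}{u_j}|\big),
\]
where $\Theta$ depends only on earlier vertices. Let $j\le n-10$ and condition on those vertices. The standard deviation of the scalar product is at most $C/(\mu\varepsilon\sqrt{n-j})$. Its mean is at most $\sqrt n\,\varepsilon^{-1}\|\E_{j-1}\,g(u_j)\otimes u_j\|_2$ in absolute value. As in Lemma~\ref{frames}(b), the last norm has second moment at most $CR^2(n-j)^{-3/2}$. So the total expected loss is at most $n^{0.8}$.

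By Lemma~\ref{centering} we can, with probability at least $1-e^{-n}$, replace the $\phi(u_j)$ by points of $L$ with sum zero. The squared changes add up to at most $n^{0.6}$. Since $|\Phi|\le n\log n$ on these matrices, we obtain an admissible $M$ with $\Phi(M)\ge\Phi(M^*)-n^{0.991}$.

It remains to remove $\varepsilon$. Let $t=n^{-1/400}$, and let $y_1',\dots,y_{n+1}'$ be independent copies of $\hat y$. Their covariance is at least $I/(2n)$, and $[y']$ does not change when they are all translated. The determinant is affine in each $y_i'$. So $\E\det(M+t[y'])^2$ depends only on the covariances, and monotonically. Let $Z$ be a standard Gaussian matrix, and let $e_j$ be the elementary symmetric functions of the eigenvalues of $M^TM$. Using $j!\ge x^je^{-x}$ with $x=4n\varepsilon^2/t^2=4n^{0.985}$, we get
\[
\E\det(M+t[y'])^2\ge\E\det\Big(M+\frac t{2\sqrt n}Z\Big)^2=\sum_jj!\Big(\frac{t^2}{4n}\Big)^je_{n-j}\ge e^{2\Phi(M)-x}.
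\]
The event $|\sum y_i'|>R^{46}\sqrt n$ has probability at most $e^{-cnR^2}$. Its contribution is negligible, since the determinant is at most $(CR)^n$. Outside this event, minus the mean of the $y_i'$ lies in $R^{47}L$ by \eqref{basic}. Then $(M+t[y'])/(1+2tR^{47})$ is admissible, and the lemma follows.
\end{proof}

\begin{proposition}\label{large}
Theorem~\ref{dual} holds if $\eta\ge R^{-20}$.
\end{proposition}

\begin{proof}
Lemma~\ref{rounding} with $k=0$ and $y^*=y$ has $M^*=I$. It gives $\D(L)\ge-n^{0.998}\ge-R^{-4}n\eta^2$.

Let $L$ be spread. Take $k=m$, $t=\theta^{1/4}$, and $y^*$ from Lemma~\ref{gain}(c). Lemma~\ref{centering} gives $y_1^*,\dots,y_m^*\in L$ with sum zero and $\E\sum|y_i^*-y_i|^2\le n^{0.6}$; take them all zero on the exceptional event. Put
\[
\bar D=c_n(n+1-m)\,\E_m\,\delta\otimes u_{m+1},\qquad A=N_m+t\bar D .
\]
By Lemma~\ref{frames}(b), $\E\|M^*-I-A\|_2^2\le Cn^{2/3}$. Hence $\E\Phi(M^*)\ge\E\Phi(I+A)-n^{0.85}$.

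By \eqref{Phi}, the left side in Lemma~\ref{det} is at most $\Phi(I+A)$. We apply that lemma with $X=t(\Pi N_m\bar D+\bar D\Pi N_m)$. Lemma~\ref{gain} gives
\[
\E(\tr\bar D-\tr N_m\bar D)\ge c\theta n\eta^2,\qquad\E\|\bar D\|_2^2\le C\theta n\eta^2 .
\]
With $G=\operatorname{span}(u_1,\dots,u_m)$ we have $N_m^2=N_mP_GN_m$, and $\E|P_Gz_i|^2\le C\theta\eta^2$ for $i\le m$. So $\E\|N_m^2\|_1\le C\theta^{3/2}n\eta^2$. Together with Lemma~\ref{frames}(e), this yields
\[
\E\Phi(I+A)\ge\theta n\eta^2\Big(ct-C\log^2n\,\big(\theta^{1/2}+t^{4/3}+tR^{-1/2}\big)\Big)\ge cR^{-1/16}n\eta^2 .
\]
Lemma~\ref{rounding} completes the proof.
\end{proof}

\subsection{Deduction of Theorems~\ref{main} and~\ref{center}}
Take $p$, $A$, $K$ and $L$ from Proposition~\ref{position}, and suppose $K\ne B_2^n$. If $\Delta>R^{-3}n\eta^2$, the first part of Theorem~\ref{dual} gives $\D(L)+\Delta>0$. Otherwise $L$ is spread, and
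\[
\D(L)+\Delta\ge n\eta^2\big(R^{-11/4}-CR^{-3}\log n\big)>0 .
\]
Let $M$ attain $\D(L)$, and let $T_0$ be an inscribed regular simplex with $MT_0\subset L\subset K^\circ$. The simplex $(MT_0)^\circ$ contains $K$ and has barycenter $0$. Its volume is $\beta_ne^{-\D(L)-\Delta}\vol(K)$. Going back to $K_p$, we have proved:

\smallskip
{\sl For some $p$ there is a simplex $S\supset K_p$ with barycenter $p$ and $\vol(S)\le\beta_n\vol(K_p)$. The inequality is strict unless $K_p$ is an ellipsoid.}
\smallskip

\begin{proof}[Proof of Theorem~\ref{main}]
Apply this to a constant family. In the symmetric case $p$ is the center.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{center}]
Assume $x=0$. For $\lambda>0$, apply the statement above to
\[
K_p=K+\Big[0,\,-\frac{\lambda p}{\max(1,\|p\|_K)}\Big].
\]
For the resulting $p$, Proposition~\ref{position} gives $-(K_p-p)\subset n^2(K_p-p)$. Choose a linear functional $\ell$ with $\ell\le1$ on $K$ and $\ell(p)=\|p\|_K$. Then $\ell\le1$ on $K_p$, so $\|p\|_K\le1$ and $-\lambda p\in K_p$. Thus $(1+\lambda)p\in n^2(K_p-p)$, and applying $\ell$ gives $(1+\lambda)\|p\|_K\le n^2$.

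In particular $K$ contains the segment $[0,\lambda p/n^2]$. The volume of $K$ is at least $1/n$ times the length of any chord times the volume of its projection along that chord. Hence
\[
\vol(K_p)=\vol(K)+\lambda|p|\vol_{n-1}(P_{p^\perp}K)\le(1+n^3)\vol(K).
\]
As $\lambda\to\infty$, the barycenter $p$ tends to $0$. The simplices contain $K$ and have bounded volume, so a subsequence converges to the required one. The last assertion follows from Stirling's formula, since $S_\circ(B_2^n)=\beta_n^{1/n}$.
\end{proof}

\section{The case of the cube}\label{s4}

The restriction on the dimension in Theorem~\ref{main} is necessary. We include a proof of Hoehner's observation.

\begin{example}
Let $S$ contain $K=[-\frac12,\frac12]^n$, and let $\ip{a_j}x+b_j$, $0\le j\le n$, be its barycentric coordinates. Then $b_j\ge\frac12\sum_i|a_{ji}|$, $\sum b_j=1$ and $\sum a_j=0$. So the numbers $t_i=\frac12\sum_j|a_{ji}|$ have sum at most $1$. Each column $(a_{ji})_j$ is $t_i$ times a convex combination of differences of two coordinate vectors. Such differences form a totally unimodular system, so
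\[
|\det(a_1,\dots,a_n)|\le\prod t_i\le n^{-n},\qquad\text{that is,}\qquad\vol(S)\ge\frac{n^n}{n!}.
\]
This exceeds $\beta_n$ when $\vol(B_2^n)>\sqrt{n+1}\,(1+1/n)^{n/2}$, which is the case for $2\le n\le7$. Hence $n_0\ge8$.
\end{example}

\end{document}
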